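\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The polynomials $X^2+f(Y)^2$ capture products of three primes}
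\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for all but $O((\log L)^{484})$ positive integers $b\leq L$ the polynomial $X^2+b^2$ represents a product of exactly three primes, and we obtain an asymptotic formula for a weighted count of such values. In particular, $X^2+f(Y)^2$ represents infinitely many products of exactly three primes for every non-constant integer polynomial $f$, of any degree. Similar results hold for any larger number of prime factors. The main step is a Type II estimate for $a^2+b^2$ in which $b$ runs over an arbitrary set of polylogarithmic size. It is proved by comparing the multiples of small Gaussian primes in a narrow sector with independent random lattices, to which we apply the matrix Chernoff bound. The method does not reach primes or products of two primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

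By the theorem of Friedlander and Iwaniec \cite{FI} on $a^2+b^4$, one coordinate of a Gaussian prime can be required to be a square. It can also be required to be a prime (Fouvry and Iwaniec \cite{fouvryi}), the square of a prime (Heath-Brown and Li \cite{hbli}), or an integer missing three given decimal digits (Pratt \cite{pratt}). Merikoski \cite{M} treated the inhomogeneous sequence $a^2+(b^2+1)^2$ as well as $a^2+(c^3+d^3)^2$, and in \cite{Msparse} he allowed an arbitrary set with at least $L^{1-\delta}$ elements up to $L$, for a small $\delta>0$. In each of these works the restricted coordinate takes at least $L^{1/2-o(1)}$ values up to $L$.

The problem behind all of them is that of a single polynomial $a^2+b^2$ with $b$ fixed. Here Iwaniec \cite{iwaniec} found values with at most two prime factors, but the parity barrier prevents his sieve from determining the number of factors. The barrier is overcome by Type II estimates, and these become harder as the sequence gets thinner. For a sequence with $x^{1-c}$ elements up to $x$, the usual Type II range $(x^{c},x^{1-2c})$ is empty once $c\geq 1/3$ (see Ford and Maynard \cite[Section 2]{FM}). This already happens for $a^2+f(b)^2$ with $f$ cubic. Harman and Lewis \cite{HL} found primes $p=a^2+b^2$ with $b<p^{0.119}$, but there $b$ has to run over a whole interval. In a related direction, Grimmelt, Merikoski, Pandey, and Pascadi \cite{GMPP} recently obtained Type II information for $a^2+h\leq x$ on average over $h\leq x^{1/3+\eps}$.

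We break the parity barrier for $a^2+b^2$ with almost no averaging over $b$, and with no assumption on the structure of the set in which $b$ lies.

\begin{theorem}\label{main1}
Let $r\geq 3$ and $L\geq 2$. For all but $O_r((\log L)^{32r+388})$ positive integers $b\leq L$ there is an integer $a$ such that $a^2+b^2$ is a product of exactly $r$ distinct primes, each larger than $L$.
\end{theorem}

Thus $b$ may be confined to a set as thin as $\{\lfloor\exp(n^{c})\rfloor: n\geq 1\}$ with $c>0$ small. For polynomials we get the following.

\begin{theorem}\label{main2}
Let $f\in\Z[Y]$ be non-constant and let $r\geq3$. Then infinitely many integers of the form $a^2+f(b)^2$ are products of exactly $r$ distinct primes.
\end{theorem}

Both results come from an asymptotic formula. For large $X$ put
\begin{equation}\label{parameters}
\LL:=\log X,\qquad H:=\exp(\LL^{1/4}),\qquad D:=\exp(\LL^{2/5}),\qquad N:=X/D.
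\end{equation}
Let $\PP$ be the set of primes $p\equiv 1\,(4)$ in $(D,2D]$, and let $P$ be the product of all primes up to $2D$. Fix a non-zero smooth function $\psi\geq0$ supported on $[1,2]$. Let $\rho_b(d)$ be the number of solutions of $a^2+b^2\equiv0\,(d)$, write $\rho=\rho_1$, and let
\[
\mathfrak{S}(b):=\prod_{\ell\text{ prime}}\frac{1-\rho_b(\ell)/\ell}{1-1/\ell}
\]
be the Bateman--Horn constant of $a^2+b^2$.

\begin{theorem}\label{main3}
Let $A>0$, and let $|\alpha(m)|\leq1$ be any coefficients supported on $X<m\leq 2X$ with $(m,P)=1$. Then for all but $O_A(\LL^{8A+105})$ positive integers $b\leq H$ we have
\[
\sum_{a\geq1}\ \sum_{\substack{a^2+b^2=mnp\\ n\textup{ prime},\ p\in\PP}}\alpha(m)\psi(n/N)\log n=M(b)+O(X\LL^{-A}),
\]
where
\[
M(b):=\mathfrak{S}(b)\sqrt{N}\int_0^\infty\psi(t^2)\,dt\ \sum_m\frac{\alpha(m)\rho(m)}{\sqrt m}\sum_{p\in\PP}\frac{2}{\sqrt p}.
\]
\end{theorem}

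\begin{remark}
These results fall short of producing primes. The argument needs two large factors of nearly equal size and a small factor $p$, so three prime factors is its limit. It also says nothing about any prescribed $b$. For a set of $T$ values of $b$ we save a power of $T$, and this has to make up for several factors of $\log X$. We have not tried to reduce the exponents of the logarithms.
\end{remark}

\begin{remark}
We use the zero-free half-plane for Dirichlet $L$-functions of \cite{openaiRH} once, in Lemma \ref{pntlemma}, to rule out an exceptional real zero. All other results that we quote are classical.
\end{remark}

\subsection{Sketch of the arguments}

Let $B\subseteq(L,2L]$ be a set of $T$ integers, with $L\leq H$. Write $[z,w]:=\Im(\overline zw)$ for the determinant of two Gaussian integers. After factoring $a+ib=\overline zwu$, the Type II sum takes the form
\[
\sum_{|w|^2\sim N}\beta_w\sum_{|u|^2\in\PP}F(wu),\qquad F(W)=\sum_{\substack{|z|^2\asymp X\\ [z,W]\in B}}\pm g(z).
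\]
The relation $[z,W]\in B$ defines a graph of degree about $T$ on about $X$ vertices. We know nothing about the spectrum of this graph, and it is far too sparse for Poisson summation. What we use is that the relation is invariant under $\SL_2(\Z)$.

Applying Cauchy--Schwarz in $w$ and putting $\Omega=wu_1u_2$, we are led to
\[
\sum_{u_1\neq u_2}\sum_\Omega F(\Omega/u_1)F(\Omega/u_2).
\]
We restrict $\Omega$ to a sector of angle $L/X$. Such a sector contains about $LD$ lattice points, and a change of basis $\sigma\in\SL_2(\Z)$ turns it into a roughly round region. In the new coordinates $F(\Omega/u)$ lies in the image of a matrix $A_u$, which depends on $u$ essentially only through the sublattice $\sigma^{-1}(u\Z[i])$. As the sector varies, any $\LL^{1/2}$ of these sublattices behave like independent random variables. This is enough to transfer a tail bound from the fully independent model, where the matrix Chernoff bound shows that the matrices $A_u$ are jointly almost orthogonal. The saving is $T^{-1/2}\LL^{O(1)}$.

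The almost orthogonality fails on a subspace of low dimension, which detects the averages of $\sum_uF(\Omega/u)$ over residue classes in the sector. We expand these averages in the characters $(z/|z|)^k$. The sum over $u$ saves a power of $D$ except for a sparse set of $k$. For that set we open up $F$ and get cancellation from the variable $w$, using the Weil bound and a zero-free region of Vinogradov--Korobov type.

Several of these ideas have been used before. Cauchy--Schwarz against a small prime variable is the method of Daboussi and K\'atai \cite{katai}, and passing to common multiples is a basic step in the work of Walsh \cite{walsh}. High moments of graphs attached to small prime divisors were used by Helfgott and Radziwi\l\l{} \cite{HR}. They were applied to Type II sums over shifted primes in \cite{openaiPD}, which is the closest in spirit to our argument. Lemma \ref{randomlemma} adapts the standard analysis of random subdictionaries (see Tropp \cite{troppdict}). Splitting the frequencies according to the size of a short sum over primes follows Matom\"aki and Radziwi\l\l{} \cite{MR}; see J\"arviniemi and Ter\"av\"ainen \cite{JT} for Gaussian almost primes in almost all sectors. Our Type I estimate is a variant of the dispersion argument in \cite{iwaniec}, and Section \ref{Fsection} uses the bilinear argument of Duke, Friedlander, and Iwaniec \cite{DFI}.

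In Section \ref{setupsection} we state the Type I and Type II estimates, and in Section \ref{typeisection} we prove the former. Section \ref{typeiisection} reduces the latter to a mean square bound. The tools for this bound are prepared in Sections \ref{frequencysection} and \ref{chernoffsection}, and it is proved in Section \ref{propersection}. The theorems are deduced in Section \ref{finalsection}.

\subsection{Notations}
We write $n\sim N$ for $N<n\leq2N$, $e(x):=e^{2\pi ix}$, and $e_q(x):=e(x/q)$. A bar over a rational integer denotes its inverse to the relevant modulus, and a bar over a Gaussian integer denotes complex conjugation. The non-principal character modulo $4$ is $\chi_4$. Implied constants may depend on the fixed smooth functions and on the parameters $A$, $A'$.

We identify $\Z[i]$ with $\Z^2$, and call an element \emph{primitive} if no rational prime divides it. We put $\xi(z):=z/|z|$. We will use the identity
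\begin{equation}\label{cramer}
[W,W']\,z=[z,W']\,W-[z,W]\,W',
\end{equation}
and the fact that a symmetric convex set of area $V$ contains $O(1+V/n)$ primitive points from any sublattice of index $n$.

For vectors $\|\cdot\|$ is the Euclidean norm and for matrices it is the operator norm. The transpose of a real matrix $A$ is $A^*$, and $A\preceq A'$ means that $A'-A$ is positive semi-definite.

\section{The set-up}\label{setupsection}

We keep the parameters \eqref{parameters}. Note that $H=D^{o(1)}$ and $D=X^{o(1)}$. By linearity it suffices to prove Theorem \ref{main3} for $0\leq\alpha\leq1$, which we assume from now on. For coefficients $\beta(n)$ define
\[
S(b;\beta):=\sum_{a\geq1}\ \sum_{\substack{a^2+b^2=mnp\\ p\in\PP}}\alpha(m)\beta(n).
\]
We compare the primes with the integers free of small prime factors, setting
\[
\beta_0(n):=\bm 1_{n\text{ prime}}\,\psi(n/N)\log n,\qquad
\beta^\#(n):=\frac{4}{\pi\kappa}\bm 1_{(n,P)=1}\,\psi(n/N),
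\]
where
\[
\kappa:=\prod_{\ell\mid P}\Big(1-\frac1\ell\Big)\Big(1-\frac{\chi_4(\ell)}{\ell}\Big)\gg\LL^{-1}
\]
is the density of Gaussian integers with norm coprime to $P$.

Until Section \ref{finalsection} we fix $1/2\leq L\leq H$ and a non-empty set of integers
\[
B\subseteq(L,2L],\qquad T:=|B|\leq 2H.
\]

\begin{prop}[Type I estimate]\label{typeiprop}
We have
\[
\sum_{b\in B}|S(b;\beta^\#)-M(b)|\ll XT^{7/8}\LL^{13}.
\]
\end{prop}

\begin{prop}[Type II estimate]\label{typeiiprop}
We have
\[
\sum_{b\in B}|S(b;\beta_0-\beta^\#)|\ll XT^{7/8}\LL^{2}.
\]
\end{prop}

\section{Type I information}\label{typeisection}

\subsection{Lemmas}
The following is the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} with level $\exp(\LL^{4/5})=X^{o(1)}$.

\begin{lemma}\label{sievelemma}
There are weights $|\lambda_d^\pm|\leq1$, supported on $d\mid P$ with $d\leq\exp(\LL^{4/5})$, such that
\[
\sum_{d\mid n}\lambda_d^-\leq\bm1_{(n,P)=1}\leq\sum_{d\mid n}\lambda_d^+,
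\]
and such that for any multiplicative $\gamma$ with $0\leq\gamma(\ell)\leq\min\{1/2,2/\ell\}$ on primes
\[
\sum_d\lambda_d^\pm\gamma(d)=(1+O(D^{-1/2}))\prod_{\ell\mid P}(1-\gamma(\ell)).
\]
\end{lemma}

For primitive $w$ let $\nu(w)$ be the class $\nu$ modulo $|w|^2$ for which $\overline w\mid\nu+i$. The map $w\mapsto(|w|^2,\nu(w))$ is four-to-one onto the pairs $(n,\nu)$ with $\nu^2+1\equiv0\,(n)$. For $k=0$ the next lemma goes back to Hooley \cite{hooley}. The case $k\neq0$ will be needed in Section \ref{frequencysection}.

\begin{lemma}\label{weillemma}
Let $Y\geq2$, and let $h,E,k$ be integers with $1\leq|h|,E\leq Y^{1/100}$ and $|k|\leq Y^{101/100}$. Let $v\in\Z[i]$ satisfy $(|v|^2,E)=1$. Then for all $Y'\leq Y$
\[
\sum_{\substack{w\textup{ primitive}\\ |w|^2\leq Y',\ w\equiv v\,(E)}}\xi^k(w)\,e_{|w|^2}\big(h\overline E\nu(w)\big)\ll Y^{1-1/800}.
\]
\end{lemma}

\begin{proof}
Write $w=r+is$ and $n=r^2+s^2$, so that $\nu(w)\equiv-r\overline s\,(n)$. By symmetry and a trivial bound we may assume $s\geq Y^{0.49}$. Write $s=s_1s_2$, where $s_2$ is the product of the primes $\ell\nmid E$ dividing $s$ exactly once. The sum of $s_1^{-2/3}$ over all possible $s_1$ is $\ll_\eps E^\eps$. Hence only $O(Y^{1/2-1/400})$ values of $s$ have $s_1>Y^{0.01}$, and we discard these.

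By reciprocity we have, modulo $1$,
\[
-\frac{hr\,\overline{sE}}{n}\equiv\frac{hr\overline n}{sE}-\frac{hr}{sEn}
\equiv\frac{h\,\overline{rs_1E}}{s_2}+\frac{hr\,\overline{ns_2}}{s_1E}+O(Y^{-0.9}).
\]
Fix $s$ and write $r=r_0+s_1Ej$ with $r_0$ fixed. The second fraction is then constant, and it suffices to prove that
\begin{equation}\label{jsum}
\sum_{\substack{j\in I\\ (j+j_0,s_2)=1}}e_{s_2}\big(h'\,\overline{j+j_0}\big)e(\phi(j))\ll JY^{-1/800},\qquad J:=\frac{\sqrt Y}{s_1E}\geq Y^{0.48}.
\end{equation}
Here $I$ is an interval of length $O(J)$, $(h',s_2)=(h,s_2)$, and $2\pi\phi(j)=k\arg(r+is)$. Thus $\phi^{(4)}\ll|k|(s_1E)^4s^{-4}\ll Y^{-0.87}$.

Apply van der Corput's inequality three times, with shifts $1\leq t_1,t_2,t_3\leq M:=Y^{0.01}$. This bounds the sum in \eqref{jsum} by $J(1/M+\Sigma/J)^{1/8}$, where $\Sigma$ is the largest absolute value of the differenced sums. The third difference of $\phi$ has total variation $O(1)$ on $I$, so it can be removed by partial summation. What remains is the rational phase
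\[
\frac{h'}{s_2}\sum_{\bm\epsilon\in\{0,1\}^3}\pm\,\overline{j+j_0+\bm\epsilon\cdot\bm t}.
\]
Let $\Delta:=h\prod_{\bm\epsilon\neq\bm0}\bm\epsilon\cdot\bm t\ll Y^{0.08}$. Modulo each prime $\ell\mid s_2$ with $\ell\nmid\Delta$, the rational function has a simple pole at $-j_0$. The Weil bound \cite[Theorem 5]{bombieri} then gives $O(\sqrt\ell)$ for the complete sum twisted by any additive character. At the other primes we use the trivial bound. Completing the sum, we find
\[
\Sigma\ll_\eps Y^\eps(1+J/s_2)(s_2|\Delta|)^{1/2}\ll Y^{1/3}\leq J/M,
\]
and \eqref{jsum} follows.
\end{proof}

\subsection{Proof of Proposition \ref{typeiprop}}
Since $\alpha\geq0$, the sum $S(b;\beta^\#)$ lies between the two quantities
\[
\frac{2}{\pi\kappa}\sum_m\alpha(m)\sum_{p\in\PP}\sum_d\lambda_d^\pm\sum_{\substack{a\in\Z\\ mdp\mid a^2+b^2}}\psi\Big(\frac{a^2+b^2}{mpN}\Big).
\]
Write $q=dp$. We have $(m,bq)=1$, so by Poisson summation the inner sum equals
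\[
\frac1q\sum_{\nu^2+1\equiv0\,(m)}\ \sum_{\mu^2+b^2\equiv0\,(q)}\ \sum_{h\in\Z}J_{b,p}(m,h/q)\,e_m(hb\nu\overline q)\,e_q(h\mu\overline m),
\]
where
\[
J_{b,p}(m,x):=\int_\R\psi\Big(\frac{m^2y^2+b^2}{mpN}\Big)e(-xy)\,dy.
\]
Both $J_{b,p}$ and $m\,\partial_mJ_{b,p}$ are $\ll_j(1+|x|)^{-j}$ for every $j$.

\subsubsection{The main term}
We have
\[
J_{b,p}(m,0)=2\sqrt{pN/m}\int_0^\infty\psi(t^2)\,dt+O(1/X).
\]
Since $\rho_b(p)=\rho_b(p^2)=2$ and $L(1,\chi_4)=\pi/4$, Lemma \ref{sievelemma} gives
\begin{align*}
\frac4{\pi\kappa}\sum_d\lambda_d^\pm\frac{\rho_b(dp)}{dp}
&=(1+O(D^{-1/2}))\frac2p\cdot\frac4\pi\prod_{\ell\mid P}\frac{1-\rho_b(\ell)/\ell}{(1-1/\ell)(1-\chi_4(\ell)/\ell)}\\
&=(1+O(D^{-1/2}))\frac2p\,\mathfrak S(b).
\end{align*}
Hence $h=0$ contributes $M(b)+O(X\LL D^{-1/2})$ for either sign.

\subsubsection{Bounding the non-zero frequencies}
Let $E(b)$ be the contribution of $h\neq0$. We truncate at $|h/q|\leq X^\eps$, for a small fixed $\eps>0$, with a negligible error. Write $|E(b)|=\pm E(b)$, sum over $b\in B$, and apply Cauchy--Schwarz in $(m,\nu)$. We extend this sum to all $m\sim X$ and all roots $\nu$, keeping the condition $(m,q)=1$ inside the square. There are $O(X)$ such pairs. After expanding the square, the phase involving $\nu$ is
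\[
e_m\big((hbq'-h'b'q)\,\overline{qq'}\,\nu\big).
\]
If $hbq'\neq h'b'q$, we parametrize $(m,\nu)$ by primitive $w$, split into classes modulo $qq'$, and apply Lemma \ref{weillemma} with $k=0$ and partial summation. These terms contribute $O(X^{1-1/1000})$ in total if $\eps$ is small enough.

In the remaining terms $x=h/q$ and $x'=h'/q'$ satisfy $bx=b'x'$. A given $q$ arises from at most $\tau(q)^2$ triples $(d,p,\mu)$. Hence a rational number $x$ with reduced denominator $t$ has total weight
\[
\ll(1+|x|)^{-2}\sum_{q\leq X,\ t\mid q}\frac{\tau(q)^2}q\ll(1+|x|)^{-2}\frac{\tau(t)^2}{t}\LL^4.
\]
Write $b/b'=b_1/b_2$ and $x=j/t$ in lowest terms. Then $x'$ has denominator $tb_2/((j,b_2)(t,b_1))$. So the pair $(b,b')$ contributes
\[
\ll X\LL^8\frac{\tau(b_2)^2}{b_2}\sum_{t\leq X}\frac{\tau(t)^4(t,b_1)}{t^2}\sum_{j\neq0}\frac{(j,b_2)}{(1+|j|/t)^2}
\ll X\LL^{24}\frac{\tau(b_1)^5\tau(b_2)^3}{b_2}.
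\]
This is $\ll X\LL^{24}b_2^{-1/2}$, because $b_1<2b_2$. For a given $b$ there are at most $2y^2$ values of $b'$ with $b_2\leq y$, and therefore $\sum_{b'\in B}b_2^{-1/2}\ll T^{3/4}$. We conclude that
\[
\sum_{b\in B}|E(b)|\ll\kappa^{-1}\big(X\cdot XT^{7/4}\LL^{24}\big)^{1/2}\ll XT^{7/8}\LL^{13}.\qed
\]

\section{Type II information: initial reductions}\label{typeiisection}

Let $\beta:=\beta_0-\beta^\#$. Put $\beta_w:=\beta(|w|^2)$ for primitive $w$, and $\beta_w:=0$ otherwise. Let $\U$ consist of one Gaussian prime of norm $p$ for each $p\in\PP$, and define
\[
f(W):=\sum_{W=wu,\ u\in\U}\beta_w.
\]
Then $f$ is supported on primitive $W$ with $X\leq|W|^2\leq4X$. Since $|w|^2$ is coprime to $P$, the sum has at most one non-zero term, and so $f\ll\LL$.

For $b\in B$ choose $c_b=\pm1$ with $c_bS(b;\beta)\geq0$, and put $c_t:=0$ for real $t\notin B$. Fix a smooth function $0\leq\omega\leq1$ which is supported on $[1/2,5]$ and equals $1$ on $[1,4]$. Let $K$ be the real matrix, indexed by primitive Gaussian integers, with entries
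\[
K(W,z):=\omega(|W|^2/X)\,\omega(|z|^2/X)\,c_{[z,W]}.
\]
For primitive $W$ the solutions of $[z,W]=b$ differ by multiples of $W$, and likewise with the roles reversed. Hence every row and column of $K$ has $O(T)$ non-zero entries. Define
\begin{equation}\label{gFdef}
g:=K^*f\ll T\LL,\qquad F:=Kg\ll T^2\LL,
\end{equation}
where the bounds are pointwise. We let $g$ and $F$ vanish at arguments which are not primitive Gaussian integers.

In $S(b;\beta)$ the number $a^2+b^2=mnp$ has no prime factor up to $D$, so $a+ib$ is primitive. Exactly one of $\pm a+ib$ is divisible by the element $u\in\U$ of norm $p$, and the quotient has four factorizations $\overline zw$ with $|z|^2=m$. Therefore
\[
\sum_{b\in B}|S(b;\beta)|=\frac14\sum_z\alpha(|z|^2)g(z)\ll X^{1/2}\|g\|.
\]
Moreover,
\[
\|g\|^2=\sum_Wf(W)F(W)=\sum_w\beta_w\sum_{u\in\U}F(wu)\ll\LL N^{1/2}\bigg(\sum_w\Big(\sum_{u\in\U}F(wu)\Big)^2\bigg)^{1/2}.
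\]
Thus Proposition \ref{typeiiprop} is a consequence of the following.

\begin{prop}\label{properprop}
We have
\[
\sum_{w\in\Z[i]}\Big(\sum_{u\in\U}F(wu)\Big)^2\ll XDT^{7/2}\LL^4.
\]
\end{prop}

The trivial bound is $XDT^4\LL^2$, so we may assume that $T$ exceeds any given constant.

\section{Sparse sets of frequencies}\label{frequencysection}

The aim of this section is Proposition \ref{sectorprop}, which says that
\[
\Phi(\Omega):=\sum_{u\in\U}F(\Omega/u)
\]
has very small averages over residue classes in almost all sectors of angle $L/X$.

\subsection{Lemmas}

\begin{lemma}\label{angularlemma}
There is an absolute constant $\eta_1>0$ such that for $Y\geq2$, $1\leq|k|\leq Y^{20}$, $q\geq1$, and $v\in\Z[i]$
\[
\sum_{|w|^2\leq Y,\ w\equiv v\,(q)}\xi^k(w)\ll Y^{1-\eta_1}.
\]
\end{lemma}

\begin{proof}
Let $x=\sqrt Y$. The integral of $\xi^k$ over a disc centred at $0$ vanishes, and comparing with it gives the bound $O(|k|x)$. This suffices for $|k|\leq x^{1/2}$.

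For larger $k$ choose $2\leq j\leq41$ such that $\lambda:=|k|x^{-j}$ lies in $[x^{-3/2},x^{-1/2}]$. Let $\delta>0$ be a small constant, and discard the $O(x^{2-\delta})$ points with $|w|\leq x^{1-\delta}$ or $|\sin(j\arg w)|\leq x^{-\delta}$. Write $w=r+is$ and fix $s$. Then $r$ runs over $O(1)$ intervals, on which
\[
\lambda x^{-\delta}\ll|k\,\partial_r^j\arg(r+is)|=(j-1)!\,|k\Im(w^{-j})|\ll\lambda x^{j\delta}.
\]
We detect the congruence on $r$ by additive characters, which does not change this derivative. Van der Corput's $j$th derivative test \cite[Theorem 5.13]{titchmarsh} now saves a fixed power of $x$, provided that $\delta$ is small enough.
\end{proof}

Put $\eta:=\min\{\eta_1/40,10^{-4}\}$. We call a set of integers $\KK$ \emph{sparse} if $\KK\subseteq[-X^2,X^2]$ and $|\KK|\leq X^{5\eta}$.

\begin{lemma}\label{halaszlemma}
Let $\KK$ be sparse and $Y\geq X^{1/4}$. Then for any complex numbers $\mu_k$ and $a_w$
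\begin{align*}
\sum_{0<|w|^2\leq Y}\Big|\sum_{k\in\KK}\mu_k\xi^k(w)\Big|^2&\ll Y\sum_k|\mu_k|^2,\\
\sum_{k\in\KK}\Big|\sum_{0<|w|^2\leq Y}a_w\xi^k(w)\Big|^2&\ll Y\sum_w|a_w|^2.
\end{align*}
\end{lemma}

\begin{proof}
For the first bound expand the square and use Lemma \ref{angularlemma}, noting that $|\KK|\leq Y^{\eta_1}$. The second follows by duality.
\end{proof}

Let $\Lambda(w)$ denote the von Mangoldt function of the ideal $w\Z[i]$.

\begin{lemma}\label{pntlemma}
Let $X^{1/4}\leq Y\leq X$, $q\leq H^A$, and $|k|,|t|\leq X^2$. Let $\chi$ be a character of $(\Z[i]/q\Z[i])^\times$, and let $\chi_0$ be the principal character. Then
\[
\sum_{|w|^2\leq Y}\Lambda(w)\chi(w)\xi^k(w)|w|^{2it}=\bm1_{\chi=\chi_0,\,k=0}\frac{4Y^{1+it}}{1+it}+O\big(Y\exp(-\LL^{3/10})\big).
\]
\end{lemma}

\begin{proof}
The sum vanishes unless $\chi\xi^k$ is trivial on the units, in which case $\chi\xi^k$ is a Hecke character. By Coleman's theorem \cite{coleman}, its $L$-function has no zero $\sigma+i\tau$ with
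\[
\sigma\geq1-\frac{c}{\max\{\log2q,\ (\log V)^{2/3}(\log\log V)^{1/3}\}},\qquad V:=|k|+|\tau|+10,
\]
except possibly for one real zero when $k=0$ and $\chi$ is quadratic. Here $c>0$ is absolute.

Such a zero would be a zero of the zeta function of a quartic field whose discriminant $\Delta$ satisfies $\log|\Delta|\ll\LL^{1/4}$. By Stark \cite[Lemma 8]{stark}, a real zero of this function exceeding $1-(96\log|\Delta|)^{-1}$ is a zero of the zeta function of a quadratic subfield. This is impossible for $\sigma>7/8$, since Dirichlet $L$-functions have no zeros there \cite{openaiRH}.

We therefore have a zero-free region of width $\gg\LL^{-2/3}(\log\LL)^{-1/3}$ for $|\tau|\leq X^3$. The lemma follows by the usual contour integration.
\end{proof}

\begin{lemma}\label{betalemma}
Let $\KK$ be sparse, $q,|t|\leq H^A$, and $v\in\Z[i]$. Then
\[
\sum_{k\in\KK}\Big|\sum_{w\equiv v\,(q)}\beta_w\xi^k(w)|w|^{2it}\Big|^2\ll N^2H^{-A}.
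\]
\end{lemma}

\begin{proof}
Every prime factor of $q$ divides $P$, so we may assume $(|v|^2,q)=1$. We first replace $\beta_w$ by
\[
\Big(\Lambda(w)-\frac4{\pi\kappa}\sum_{d\mid|w|^2}\lambda_d^+\Big)\psi(|w|^2/N).
\]
Only $O(N/D)$ non-primitive $w$ with $|w|^2\leq2N$ have norm coprime to $P$, and only $O(N^{1/2})$ have $\Lambda(w)\neq0$ with $|w|^2$ composite. Also, $\sum_{d\mid|w|^2}\lambda_d^+-\bm1_{(|w|^2,P)=1}$ lies between $0$ and $\tau(|w|^2)$, and by Lemma \ref{sievelemma} its sum is $O(ND^{-1/2})$. By Cauchy--Schwarz the sum of the squares of the changes is thus $O(ND^{-1/5})$. This is acceptable by Lemma \ref{halaszlemma}.

For $k=0$, Lemmas \ref{pntlemma} and \ref{sievelemma} show that the two terms have the same main term
\[
\frac{4}{|(\Z[i]/q\Z[i])^\times|}\int\psi(x/N)x^{it}\,dx,
\]
with an error $NH^{O(1)}\exp(-\LL^{3/10})$.

Now let $k\neq0$. The sieve term is $O(N^{1-\eta_1+o(1)})$ by Lemma \ref{angularlemma}. In the other term we detect the congruence by characters $\chi$, and apply Vaughan's identity for ideals with both parameters equal to $N^{1/3}$. Its Type I sums have a smooth variable of norm $\geq N^{1/3}$, so they are $O(N^{1-\eta_1/3+o(1)})$ by Lemma \ref{angularlemma}. These bounds are acceptable since $|\KK|\leq X^{\eta_1/8}$.

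In the Type II sum we use a dyadic decomposition and the Mellin transform of $\psi$, truncated at height $X$. This reduces it to $O(\LL)$ products $A_1(k)A_2(k)$ of lengths $Y_1,Y_2\gg N^{1/3}$ with $Y_1Y_2\asymp N$. Here $A_1$ is a difference of two sums as in Lemma \ref{pntlemma}, and $A_2$ has divisor-bounded coefficients. By Lemmas \ref{pntlemma} and \ref{halaszlemma}
\[
\sum_{k\in\KK,\,k\neq0}|A_1(k)A_2(k)|^2\ll Y_1^2\exp(-2\LL^{3/10})\,Y_2^2\LL^{O(1)}.
\]
As $\exp(\LL^{3/10})$ exceeds every fixed power of $H$, the lemma follows.
\end{proof}

\subsection{The function $F$ at sparse frequencies}\label{Fsection}

\begin{lemma}\label{Flemma}
Let $\KK\subseteq[-XH^A,XH^A]$ be sparse, $q,|t|\leq H^A$, and $v\in\Z[i]$. Then
\[
\sum_{k\in\KK}\Big|\sum_{W\equiv v\,(q)}F(W)\xi^k(W)|W|^{it}\Big|^2\ll X^2H^{-A}.
\]
\end{lemma}

\begin{proof}
In this proof the exponent in $H^{O(1)}$ may depend on $A$. We have
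\[
F(W)=\sum_{W_0}f(W_0)\sum_zK(W,z)K(W_0,z).
\]
Fix $b=[z,W_0]$, $b'=[z,W]$, and $[W_0,W]$. The last of these is $O(L)$ by \eqref{cramer}.

If $[W_0,W]=0$, then $W=W_0$ since both are primitive and $b,b'>0$. In this case we put $V=z$ and $\ell=-b$. Otherwise we put $V=W$ and $\ell=[W_0,W]$, and then $z=(b'W_0-bW)/\ell$. In both cases we sum over $W_0$ and over $V$ with $[W_0,V]=\ell\neq0$.

A rational prime dividing $z$ or $W$ must divide $b\ell$. Hence the conditions that $z$ and $W$ are primitive Gaussian integers and that $W\equiv v\,(q)$ depend only on $W_0$ and $V$ modulo $q':=qb|\ell|$. We fix $W_0\equiv v_0$ and $V\equiv v_1\,(q')$. Altogether we have split the sum into $H^{O(1)}$ parts.

Let $m=|W_0|^2$, which is coprime to $q'$, and write $V=W_0(a+i\ell)/m$. The conditions on $V$ become
\[
a\equiv\ell\nu(W_0)\,(m),\qquad a+i\ell\equiv\overline{v_0}v_1\,(q').
\]
We have $|a|\asymp X$ and $\xi^k(V)=\xi^k(W_0)\xi^k(a+i\ell)$. So the summand is $f(W_0)\xi^k(W_0)G_k(m/X,a/m)$, where $G_k$ is smooth and supported in a fixed compact subset of $(0,\infty)\times\R$. Since $|k\ell|\leq XH^{O(1)}$, the derivatives of $G_k$ of order at most $4$ are $\ll H^{O(1)}$, uniformly in $k$.

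Apply Poisson summation in $a$ and Mellin inversion in $m$. By Minkowski's inequality, the $\ell^2(\KK)$ norm of each part is
\begin{equation}\label{minkowski}
\ll H^{O(1)}\sum_{h\in\Z}\int_\R\frac{\|\Sigma_{h,\tau}\|_{\ell^2(\KK)}}{(1+h^2)(1+\tau^2)}\,d\tau,
\end{equation}
where
\[
\Sigma_{h,\tau}(k):=\sum_{W_0\equiv v_0\,(q')}f(W_0)\xi^k(W_0)m^{i\tau}e_m\big(h\ell\,\overline{q'}\,\nu(W_0)\big).
\]
Lemma \ref{halaszlemma} gives $\|\Sigma_{h,\tau}\|\ll X\LL$ for all $h$ and $\tau$. It therefore suffices to show, for any fixed $A'$, that $\|\Sigma_{h,\tau}\|\ll XH^{-A'}$ when $|h|,|\tau|\leq H^{A'}$.

For $h=0$ we write $W_0=wu$, fix $u$, and apply Lemma \ref{betalemma}.

Let $h\neq0$. With $W_0=wu$, $n=|w|^2$, and $p=|u|^2$, we have $p\nmid n$, and the exponential factors as
\[
e_n\big(h\ell\,\overline{q'p}\,\nu(w)\big)\,e_p\big(h\ell\,\overline{q'n}\,\nu(u)\big).
\]
Let $\sum_{k\in\KK}|\mu_k|^2=1$. Apply Cauchy--Schwarz in $w$ to $\sum_k\mu_k\Sigma_{h,\tau}(k)$. We extend the sum to all primitive $w$ with $n\leq2N$, keeping the conditions $wu\equiv v_0\,(q')$ and $(n,q'p)=1$ inside the square.

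The terms $u=u'$ contribute $O(DN)$ by Lemma \ref{halaszlemma}. For $u\neq u'$ we split $w$ into classes modulo $E:=q'pp'=X^{o(1)}$. The sum over $w$ is then a constant of modulus at most $1$ times
\[
\sum_w\xi^{k-k'}(w)\,e_n\big(h\ell(p'-p)\overline E\nu(w)\big),
\]
which is $O(N^{1-1/800})$ by Lemma \ref{weillemma}. Hence
\[
\|\Sigma_{h,\tau}\|^2\ll N\LL^2\big(DN+|\KK|N^{1-1/800}X^{o(1)}\big)\ll X^2\LL^2/D,
\]
which is more than we need in \eqref{minkowski}.
\end{proof}

\subsection{Averages over narrow sectors}
Fix a real smooth function $\varphi$ supported on $[-1,1]$ with $\int\varphi^2=1$. Put
\[
Q:=X/L,\qquad y_\theta(\Omega):=Q\arg(e^{-i\theta}\Omega),\qquad\varphi_\theta(\Omega):=\varphi(y_\theta(\Omega)),
\]
where the argument is taken in $(-\pi,\pi]$.

\begin{prop}\label{sectorprop}
For $q\leq H^2$, $v\in\Z[i]$, and $s,t\in\R$ let
\[
R(\theta)=R(\theta;q,v,s,t):=\sum_{\Omega\equiv v\,(q)}\Phi(\Omega)\varphi_\theta(\Omega)e^{isy_\theta(\Omega)}|\Omega|^{it}.
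\]
Then $\int_0^{2\pi}|R(\theta)|^2d\theta\ll D^2H^{O(1)}$, with an absolute exponent. If $|s|,|t|\leq H^A$, then the integral is $\ll D^2H^{-A}$.
\end{prop}

\begin{proof}
Write $\Omega=Wu$, and split $W$ and $u$ into classes modulo $q$ at the cost of a factor $H^{O(1)}$. By Parseval's identity it remains to bound
\begin{equation}\label{parseval}
\frac1{Q^2}\sum_{k\in\Z}\frac{|U(k)|^2|\widetilde F(k)|^2}{(1+|s-k/Q|)^2},
\end{equation}
where
\[
U(k):=\sum_{u\in\U,\ u\equiv v_1\,(q)}\xi^k(u)|u|^{it},\qquad\widetilde F(k):=\sum_{W\equiv v_2\,(q)}F(W)\xi^k(W)|W|^{it}.
\]
The arguments of primitive Gaussian integers of norm at most $Y$ are $\gg1/Y$ apart. By the large sieve, the sum of $|\widetilde F(k)|^2$ over any interval of length $Q$ is therefore $\ll X^2H^{O(1)}$. Since $|U(k)|\leq D$, this gives the first claim.

It also shows, for any $A'\geq A$, that the terms with $|s-k/Q|>H^{A'}$ or $|U(k)|\leq D^{1-\eta}$ contribute $\ll D^2H^{O(1)-A'}$ to \eqref{parseval}. Let $\KK$ be the set of the remaining $k$. For $|s|\leq H^A$ these satisfy $|k|\leq4XH^{A'}$.

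Let $j:=\lceil2\LL/\log D\rceil$. Products of $j$ elements of $\U$ are primitive, have norm at most $(2D)^j$, and occur with multiplicity at most $j!$. Applying the large sieve to $U(k)^j$, we get
\[
|\KK|D^{2j(1-\eta)}\ll(2D)^jj!D^j.
\]
Thus $|\KK|\leq X^{4\eta+o(1)}$, so $\KK$ is sparse. By Lemma \ref{Flemma} its contribution to \eqref{parseval} is $\ll D^2H^{O(1)-A'}$ as well. We conclude by taking $A'$ large.
\end{proof}

\section{Applications of the matrix Chernoff bound}\label{chernoffsection}

We need the following form of the matrix Chernoff bound \cite[Theorem 1.1]{tropp}.

\begin{lemma}\label{chernofflemma}
Let $Y_j$ be finitely many independent random positive semi-definite $n\times n$ matrices, with $\|Y_j\|\leq\Delta$ and $\|\sum_j\mathbb EY_j\|\leq\mu$. Then
\[
\Big\|\sum_jY_j\Big\|\leq6\mu+\LL\Delta
\]
with probability at least $1-n2^{-\LL}$.
\end{lemma}

We also need the lattice point theorem for $\SL_2(\Z)$, uniformly in congruence classes (see \cite[Theorem 3.2]{NS}, for instance).

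\begin{lemma}\label{latticelemma}
There is an absolute constant $\eta_2>0$ such that for $R\geq2$ and $q\geq 1$, the proportion of $\sigma\in\SL_2(\Z)$ with $\|\sigma\|\leq R$ that reduce to a given element of $\SL_2(\Z/q\Z)$ is
\[
|\SL_2(\Z/q\Z)|^{-1}+O(q^{O(1)}R^{-\eta_2}).
\]
\end{lemma}

For $p\in\PP$ let $\fL_p$ be the set of the $p+1$ sublattices of $\Z^2$ of index $p$. Let $\fl_p:=u\Z[i]\in\fL_p$, where $u\in\U$ has norm $p$.

\begin{lemma}\label{randomlemma}
Let $1/D\leq\eps\leq1$. Let $A_\fl$, for $\fl\in\bigcup_{p\in\PP}\fL_p$, and $\cS$ be real square matrices of the same size, at most $D^2$, with $\cS$ symmetric. Suppose that
\begin{enumerate}
\item[(i)] $\|A_\fl\|\leq1$ for all $\fl$;
\item[(ii)] $\|A_\fl^*A_{\fl'}\|\leq\eps$ whenever $\fl$ and $\fl'$ have different indices;
\item[(iii)] $\sum_{p\in\PP}\frac1{p+1}\sum_{\fl\in\fL_p}A_\fl A_\fl^*\preceq\eps I+\cS$;
\item[(iv)] $\|\cS A_\fl\|\leq\eps^2$ for all $\fl$.
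\end{enumerate}
Let $R\geq X^{1/3}$. Then for all but a proportion $O(D^{-100})$ of the $\sigma\in\SL_2(\Z)$ with $\|\sigma\|\leq R$, the matrices $A_p:=A_{\sigma^{-1}\fl_p}$ satisfy
\begin{equation}\label{randombound}
\sum_{p\neq p'}\langle A_pa_p,A_{p'}a_{p'}\rangle\leq C\LL^2\eps^{1/2}\sum_p\|a_p\|^2+\eps^{-2}\Big\|\cS\sum_pA_pa_p\Big\|^2
\end{equation}
for all real vectors $a_p$. Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the eigenspaces of $\cS$ with eigenvalue greater than $\eps$, and put $A_\fl':=(I-\Pi)A_\fl$. By (iv) we have $\|\Pi A_\fl\|\leq\eps$. Hence the matrices $A'_\fl$ satisfy (i), (ii), and (iii) with $2\eps$ in place of $\eps$ and $0$ in place of $\cS$.

Let $\GG$ be the symmetric block matrix with blocks $A_p'^*A_{p'}'$ for $p\neq p'$ and zero blocks on the diagonal. The left-hand side of \eqref{randombound} is at most
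\[
\|\GG\|\sum_p\|a_p\|^2+\Big\|\Pi\sum_pA_pa_p\Big\|^2,
\]
and $\|\Pi a\|\leq\eps^{-1}\|\cS a\|$ for every $a$. So it suffices to bound $\|\GG\|$.

\emph{The independent model.} Suppose first that $A_p'=A'_{\fl(p)}$, where the $\fl(p)\in\fL_p$ are independent and uniformly distributed. For $I\subseteq\PP$ let $A_I'$ be the block row $(A_p')_{p\in I}$. Let $I$ and $J$ be disjoint. We apply Lemma \ref{chernofflemma} three times. First,
\[
\|A_J'\|^2=\Big\|\sum_{p\in J}A_p'A_p'^*\Big\|\ll\LL.
\]
Second, for each fixed $\fl\in\bigcup_{p\in I}\fL_p$,
\[
\|A_\fl'^*A_J'\|^2=\Big\|\sum_{p\in J}A_\fl'^*A_p'A_p'^*A_\fl'\Big\|\ll\eps+\LL\eps^2\ll\eps\LL.
\]
Third, condition on a choice of $(\fl(p))_{p\in J}$ for which all of these bounds hold. Then
\[
\|A_I'^*A_J'\|^2=\Big\|\sum_{p\in I}A_J'^*A_p'A_p'^*A_J'\Big\|\ll\eps\|A_J'\|^2+\LL\cdot\eps\LL\ll\eps\LL^2.
\]
The total probability of failure is at most $D^{O(1)}2^{-\LL}$.

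Label the primes of $\PP$ by distinct binary strings of a common length at most $\LL$. Sort the pairs $p\neq p'$ by the first digit at which the labels differ. This writes $\GG$ as a sum of at most $\LL$ matrices. Each is a direct sum of matrices of the form
\[
\begin{pmatrix}0&A_I'^*A_J'\\ A_J'^*A_I'&0\end{pmatrix}.
\]
Hence, for some absolute $C_1\geq1$,
\[
\|\GG\|\leq\Delta:=C_1\LL^2\eps^{1/2}\quad\text{with probability at least}\quad1-X^{-1/2}.
\]
Let $j:=\lceil\LL^{1/2}\rceil$, so that $D^j=X^{o(1)}$. We always have $\|\GG\|\leq D$, and $\GG$ has size at most $D^3$. Since $\Delta\geq1/D$, it follows that
\begin{equation}\label{moment}
\mathbb E\tr\GG^{2j}\ll D^3\Delta^{2j}.
\end{equation}

\emph{Transfer to $\SL_2(\Z)$.} The trace of $\GG^{2j}$ is a sum of at most $D^{2j}$ terms, indexed by $(p_1,\dots,p_{2j})$. Each term is bounded by $D^2$, and depends only on $\sigma$ modulo the least common multiple $q=X^{o(1)}$ of the $p_i$. For $\sigma$ uniformly distributed in $\SL_2(\Z/q\Z)$, the lattices $\sigma^{-1}\fl_p$ with $p\mid q$ are independent and uniform.

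By Lemma \ref{latticelemma}, the average of $\tr\GG^{2j}$ over $\|\sigma\|\leq R$ differs from its expectation in the independent model by $O(X^{-\eta_2/3+o(1)})$. So this average also satisfies \eqref{moment}. By Markov's inequality, the proportion of $\sigma$ with $\|\GG\|>2\Delta$ is $\ll D^34^{-j}\ll D^{-100}$.
\end{proof}

\section{Proof of Proposition \ref{properprop}}\label{propersection}

\subsection{Localization to sectors}
Expand the square. The terms $u_1=u_2$ contribute $O(XT^4\LL^2)$, which is acceptable. For $u_1\neq u_2$ the product $\Omega=wu_1u_2$ runs over all common multiples of $u_1$ and $u_2$. Since $Q\int_0^{2\pi}\varphi_\theta(\Omega)^2d\theta=1$, these terms contribute
\[
Q\int_0^{2\pi}\mathcal{O}(\theta)\,d\theta,\qquad\mathcal{O}(\theta):=\sum_{u_1\neq u_2}\sum_\Omega\varphi_\theta(\Omega)^2F(\Omega/u_1)F(\Omega/u_2).
\]
Our task is to show, for some constant $C$, that
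\begin{equation}\label{task}
\int_0^{2\pi}\mathcal{O}(\theta)\,d\theta\leq CLDT^{7/2}\LL^4.
\end{equation}

If $W$ is primitive and $Wu$ is not, then $|u|^2$ divides $Wu$. It follows that only primitive $\Omega$ contribute to $\mathcal O(\theta)$.

Define the area-preserving linear map
\[
\iota_\theta(z):=\big(Q^{-1/2}\Re(e^{-i\theta}z),\ Q^{1/2}\Im(e^{-i\theta}z)\big).
\]
Let $\RR_\theta$ be the ellipse $\|\iota_\theta(z)\|\leq C_2\sqrt{LD}$, where $C_2$ is a large constant. It contains every $\Omega$ with $|\Omega|^2\asymp XD$ and $\varphi_\theta(\Omega)\neq0$. It has $O(LD)$ primitive points, of which $O(L)$ lie in any given sublattice of index $p\in\PP$. Each such $\Omega$ is divisible by at most $\LL$ elements of $\U$, so by \eqref{gFdef}
\begin{equation}\label{trivialtheta}
\mathcal O(\theta)\ll LDT^4\LL^4.
\end{equation}
We may therefore discard any set of $\theta$ of measure $O(1/H)$.

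Call $\theta$ \emph{regular} if $\|\iota_\theta(z)\|\geq1/H$ for all non-zero $z\in\Z[i]$. The other $\theta$ have measure
\[
\ll\sum_{0<|z|\ll\sqrt Q/H}\frac1{H\sqrt Q|z|}\ll H^{-2}.
\]
For regular $\theta$ the ellipse $\RR_\theta$ contains no non-zero multiple of a prime $p\in\PP$. Hence a point $Wu\in\RR_\theta$ is primitive if and only if $W$ is.

For regular $\theta$, choosing a reduced basis gives $\sigma_\theta\in\SL_2(\Z)$ such that $M_\theta:=\iota_\theta\sigma_\theta\in\SL_2(\R)$ has norm $O(H)$. Then $\|\sigma_\theta\|\ll H\sqrt Q$, and $\sigma_\theta^{-1}\RR_\theta$ lies in the disc of radius $D^{2/3}$ centred at $0$.

If $\sigma_\theta=\sigma_{\theta'}$, then $M_\theta M_{\theta'}^{-1}=\iota_\theta\iota_{\theta'}^{-1}$. This matrix has norm $O(H^2)$ and has $\pm Q\sin(\theta-\theta')$ as an entry. Therefore
\begin{equation}\label{fibre}
\text{each }\sigma\text{ equals }\sigma_\theta\text{ on a set of }\theta\text{ of measure }O(H^2/Q).
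\end{equation}

\subsection{The local matrices}
Fix a regular $\theta$. For integers $n\in[D/2,5D]$ and $\Omega,Z\in\Z[i]$ put
\[
E_n(\Omega,Z):=\varphi_\theta(\Omega)\,\omega\Big(\frac{|\Omega|^2}{nX}\Big)\,\omega\Big(\frac{|Z|^2}{nX}\Big)\,c_{[Z,\Omega]/n}.
\]
If this is non-zero, then $Z$ makes an angle $O(1/Q)$ with $\pm\Omega$, so both $\Omega$ and $Z$ lie in $\RR_\theta$. For $\fl\in\fL_p$ let $E_\fl$ be the matrix with entries $E_p(\Omega,Z)$ for primitive $\Omega,Z\in\fl$, and zero elsewhere.

For $u\in\U$ of norm $p$ let $a_p(Z):=g(Z/u)$ for primitive $Z\in\RR_\theta$, and $a_p(Z):=0$ otherwise. Since $[zu,Wu]=p[z,W]$, we have
\begin{equation}\label{localF}
(E_{\fl_p}a_p)(\Omega)=\varphi_\theta(\Omega)F(\Omega/u),\qquad\sum_p\|a_p\|^2\ll LDT^2\LL^2.
\end{equation}
We now prove four estimates corresponding to the hypotheses of Lemma \ref{randomlemma}.

\subsubsection{Norms}
As for $K$, every row and column of $E_\fl$ has $O(T)$ non-zero entries. Hence $\|E_\fl\|\ll T$.

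\subsubsection{Two different primes}
Let $\fl\in\fL_p$ and $\fl'\in\fL_{p'}$ with $p\neq p'$. The determinant of two points of $\RR_\theta\cap\fl\cap\fl'$ is $O(LD)$ and divisible by $pp'>D^2$, so it vanishes. This set therefore has at most two primitive points. So $E_\fl^*E_{\fl'}$ is a sum of at most two outer products of rows, each row having norm $O(\sqrt T)$. Hence $\|E_\fl^*E_{\fl'}\|\ll T$.

\subsubsection{The mean}
For primitive $\Omega,\Omega'$ define
\[
\Gamma_n(\Omega,\Omega'):=\bm1_{n\mid[\Omega,\Omega']}\sum_{Z\in\Z[i]}E_n(\Omega,Z)E_n(\Omega',Z).
\]
The condition $n\mid[\Omega,\Omega']$ is an equivalence relation on primitive points, so each $Z$ contributes a positive semi-definite matrix. For $n=p$ the classes are the primitive points of the lattices in $\fL_p$, and the primitive $Z$ contribute exactly $\sum_{\fl\in\fL_p}E_\fl E_\fl^*$. Therefore
\[
\sum_{p\in\PP}\frac1{p+1}\sum_{\fl\in\fL_p}E_\fl E_\fl^*\preceq\frac1D\sum_{n\in\Z}\omega(n/D)\Gamma_n\preceq O(T)I+\cS_\theta,
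\]
where $\cS_\theta$ is the off-diagonal part of the middle expression.

To make $\cS_\theta$ explicit, write $[\Omega,\Omega']=n\ell$, $[Z,\Omega]=nb$, and $[Z,\Omega']=nb'$. For $\Omega\neq\Omega'$ we have $0<|\ell|\ll L$, and $\ell Z=b'\Omega-b\Omega'$ by \eqref{cramer}. So for primitive $\Omega,\Omega'$
\begin{equation}\label{Sformula}
\cS_\theta(\Omega,\Omega')=\frac1D\sum_{b,b'\in B}c_bc_{b'}\sum_{0<|\ell|\ll L}\bm1_{\ell\mid[\Omega,\Omega']}\bm1_{\ell\mid b'\Omega-b\Omega'}\,\Psi_{b,b',\ell}(\Omega,\Omega'),
\end{equation}
where, with $n=[\Omega,\Omega']/\ell$ and $Z=(b'\Omega-b\Omega')/\ell$,
\[
\Psi_{b,b',\ell}(\Omega,\Omega'):=\varphi_\theta(\Omega)\varphi_\theta(\Omega')\,\omega\Big(\frac nD\Big)\omega\Big(\frac{|\Omega|^2}{nX}\Big)\omega\Big(\frac{|\Omega'|^2}{nX}\Big)\omega\Big(\frac{|Z|^2}{nX}\Big)^2.
\]
By extending the sum from primes $p$ to all integers $n$, we have ensured that the only arithmetic conditions in \eqref{Sformula} are congruences modulo $\ell$.

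\subsubsection{The product $\cS_\theta E_\fl$}
By \eqref{Sformula} the entries of $\cS_\theta$ are $O(H^3/D)$. This matrix has $O(LD)$ non-zero rows, and $E_\fl$ has $O(L)$. Using the Hilbert--Schmidt norm for the relevant columns of $\cS_\theta$, we get $\|\cS_\theta E_\fl\|\ll H^5D^{-1/2}$.

\medskip
It follows that for a large constant $C_3$ the hypotheses of Lemma \ref{randomlemma} hold with
\[
A_\fl=\frac{E_\fl}{C_3T},\qquad\cS=\frac{\cS_\theta}{(C_3T)^2},\qquad\eps=\frac1T.
\]

\subsection{Application of Lemma \ref{randomlemma}}
We pass to the coordinates $\Omega=\sigma_\theta\bm x$ and $Z=\sigma_\theta\bm x'$. All the matrices are now indexed by the primitive vectors of length at most $D^{2/3}$. This change permutes each $\fL_p$, preserves the hypotheses of Lemma \ref{randomlemma}, and takes $\fl_p$ to $\sigma_\theta^{-1}\fl_p$.

In these coordinates the determinants and congruences do not involve $\theta$. The quantities $|\Omega|$ and $y_\theta(\Omega)$ are fixed functions of $M_\theta\bm x$. Hence the family of matrices depends on $\theta$ only through $M_\theta$, and its entries are Lipschitz functions of $M_\theta$ with constant $O(D)$.

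Cover the real $2\times2$ matrices of norm $O(H)$ by $O(D^{81})$ cubes of side $D^{-20}$. In each cube that contains some $M_\theta$ choose one, and apply Lemma \ref{randomlemma} to its family of matrices, with $R\asymp H\sqrt Q$. In total $O(H^2QD^{-19})$ matrices $\sigma$ are exceptional. By \eqref{fibre} the $\theta$ for which $\sigma_\theta$ is exceptional have measure $O(H^4D^{-19})$, and we discard them.

For each remaining regular $\theta$, the bound \eqref{randombound} holds with $\sigma=\sigma_\theta$ for the family chosen in the cube of $M_\theta$. We take the vectors $a_p$ from \eqref{localF}. Replacing that family by the one attached to $\theta$ changes the entries by $O(D^{-19})$, which has a negligible effect. We obtain
\begin{equation}\label{afterrandom}
\mathcal O(\theta)\leq C\big(LDT^{7/2}\LL^4+\|\cS_\theta(\varphi_\theta\Phi)\|^2\big).
\end{equation}

\subsection{Bounding the structured part}
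For regular $\theta$ the function $\varphi_\theta\Phi$ is supported on primitive points. So in
\[
\cS_\theta(\varphi_\theta\Phi)(\Omega')=\sum_\Omega\cS_\theta(\Omega,\Omega')\varphi_\theta(\Omega)\Phi(\Omega)
\]
we may use the formula \eqref{Sformula} for all $\Omega$.

Consider $\Psi_{b,b',\ell}(\Omega,\Omega')$ as a function of $\log(|\Omega|/\sqrt{XD})$ and $y_\theta(\Omega)$. It is smooth and supported in a bounded set, and its derivatives of order at most $4$ are $\ll H^{O(1)}$. Splitting $\Omega$ into classes modulo $\ell$ and applying Fourier inversion, we get, uniformly in $\Omega'$,
\[
\cS_\theta(\varphi_\theta\Phi)(\Omega')\ll\frac{H^{O(1)}}D\sum_{q\ll L}\ \sum_{v\,(q)}\iint_{\R^2}\frac{|R(\theta;q,v,s,t)|}{(1+s^2)(1+t^2)}\,ds\,dt.
\]
There are $O(LD)$ points $\Omega'$. We take the $L^2$ norm in $\theta$ and use Minkowski's inequality. We apply the second bound of Proposition \ref{sectorprop} for $|s|,|t|\leq H^A$ and the first bound elsewhere. This gives
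\[
\int_{\theta\text{ regular}}\|\cS_\theta(\varphi_\theta\Phi)\|^2d\theta\ll LDH^{O(1)-A},
\]
where the $O(1)$ is absolute. For $A$ large this is $O(LD)$. Together with \eqref{trivialtheta} and \eqref{afterrandom} it proves \eqref{task}, and with it Propositions \ref{properprop} and \ref{typeiiprop}.\qed

\section{Proofs of Theorems \ref{main1}, \ref{main2}, and \ref{main3}}\label{finalsection}

\begin{proof}[Proof of Theorem \ref{main3}]
For $1/2\leq L\leq H$ let $B$ be the set of $b\sim L$ with $|S(b;\beta_0)-M(b)|>X\LL^{-A}$, and let $T=|B|$. By Propositions \ref{typeiprop} and \ref{typeiiprop}
\[
TX\LL^{-A}\ll XT^{7/8}\LL^{13},
\]
so that $T\ll\LL^{8A+104}$. It remains to sum over the $O(\LL)$ dyadic values of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $L$ is large. Define $X$ by $\LL=(\log L)^4$, so that $H=L$. Let $\alpha$ be the characteristic function of the products of $r-2$ distinct primes which are $1$ modulo $4$ and lie in $(X^{1/(r-2)},(2X)^{1/(r-2)}]$.

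For $b\leq H$ we have
\[
\mathfrak S(b)=\prod_{\ell\nmid2b}\Big(1-\frac{\chi_4(\ell)}{\ell-1}\Big)\gg\frac1{\log\LL}.
\]
By the prime number theorem for primes which are $1$ modulo $4$,
\[
M(b)\gg_r\frac{\sqrt N}{\log\LL}\cdot\frac{\sqrt X}{\LL^{r-2}}\cdot\frac{\sqrt D}{\log D}\gg X\LL^{3/2-r}.
\]
Theorem \ref{main3} with $A=r-1$ now shows that $S(b;\beta_0)>0$ for all but $O_r(\LL^{8r+97})$ values of $b\leq L$, and $\LL^{8r+97}=(\log L)^{32r+388}$. For each non-exceptional $b$ there is a value $a^2+b^2=mnp$. The primes $n$ and $p$ and the prime factors of $m$ lie in three disjoint ranges, and all of them exceed $D>L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For large $L$ there are $\gg_fL^{1/\deg f}$ positive values $|f(b)|\leq L$. One of them is therefore not exceptional in Theorem \ref{main1}. The resulting product of $r$ primes exceeds $L$, and $L$ is arbitrary.
\end{proof}

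\end{document}
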